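\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}{Claim}[theorem]
\let\eps=\varepsilon
\newcommand{\case}[1]{\medskip\noindent\textbf{#1}}

\title{On the $2k$--$\frac k2$ conjecture: a linear bound for all trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that there is a constant $C$ such that every graph with minimum degree greater than $k/2$ and maximum degree at least $Ck$ contains every tree with $k$ edges. The first bound is best possible, and the second is best possible up to the value of $C$.
\end{abstract}

\section{Introduction}

The Erd\H os--S\'os conjecture asserts that average degree above $k-1$ forces every tree with $k$ edges. For large dense hosts it was proved in~\cite{BPS3} for trees of bounded degree and in~\cite{RS} for all trees, and in 2026 it was proved in full by GPT-6 Astra (see~\cite{RiS}). A graph with this average degree has a subgraph of minimum degree at least $\frac k2$, and one can ask what must be added to the minimum degree condition alone. The \emph{$2k$--$\frac k2$ conjecture} of Besomi, Pavez-Sign\'e and Stein~\cite{BPS1} proposes that a single vertex of degree $2k$ is enough. The factor $2$ cannot be lowered, as one sees by joining a new vertex to the larger sides of two suitable complete bipartite graphs~\cite{BPS2}.

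Hyde and Reed~\cite{HR} found that the conjecture fails as stated, and suggested that it may hold with strict inequalities (see the account in~\cite{PVW}). For an example with $k$ even, join a new vertex to all vertices of a $(\frac k2-1)$-regular graph of diameter two, which can have far more than $k$ vertices. This graph misses the tree obtained by joining a new vertex to the centres of two stars with $\frac k2-1$ leaves each.

The known positive results either restrict the tree or ask much more of the host. With minimum degree $(1+o(1))\frac k2$ and maximum degree $(2+o(1))k$, the conclusion holds for trees of maximum degree at most $k^{1/67}$ in dense hosts~\cite{BPS1}, and for trees of bounded degree in all hosts~\cite{PVW}. Davoodi, Piguet, \v{R}ada and Sanhueza-Matamala~\cite{DPRS} treat all trees, in dense hosts of minimum degree $(1+o(1))\frac k2$ with linearly many vertices of degree $(1+o(1))k$. For all trees and all hosts, Havet, Reed, Stein and Wood~\cite{HRSW} showed that minimum degree $\lfloor\frac{2k}3\rfloor$ suffices if the maximum degree exceeds a large function of $k$, and Hyde and Reed~\cite{HR} lowered the minimum degree to $\frac k2$. To our knowledge, no linear bound on the maximum degree was known in either result.

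Our main result is the strict form of the $2k$--$\frac k2$ conjecture with the factor $2$ replaced by a larger constant.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following holds for every $k\in\mathbb N$. If $G$ is a graph with $\delta(G)>\frac k2$ and $\Delta(G)\ge Ck$, then $G$ contains every tree with $k$ edges.
\end{theorem}

There is no restriction on the tree or on the order of the host. By the example above, the minimum degree condition cannot be relaxed to $\delta(G)\ge\frac k2$, whatever $C$ is. The proof gives no explicit value of $C$, and it remains open whether $C=2$ is enough.

The proof does not use the regularity lemma. It distinguishes hosts by the number of neighbours that very many vertices can have in a common set of size $O(k)$. If this number is linear in $k$, we embed a skeleton of the tree in the resulting unbalanced bipartite graph. Otherwise the neighbours of a vertex of maximum degree lead to many almost disjoint regions. The only difficult trees then have two branches of order almost $\frac k2$, each of which may need a whole region. We show that the branches can be kept apart, or else an overlap between regions gives another embedding.

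Placing a central vertex of the tree at a vertex of maximum degree goes back to~\cite{HRSW}. Treating vertices of huge degree and dense subgraphs separately is familiar from~\cite{LKS}, random greedy tree embeddings from~\cite{SV}, and the distinction between many leaves and many bare paths from~\cite{Kri}.

Theorem~\ref{thm:main} also gives the conjecture of Havet, Reed, Stein and Wood~\cite{HRSW}, that $\delta(G)\ge\lfloor\frac{2k}3\rfloor$ and $\Delta(G)\ge k$ suffice, up to a constant factor in the maximum degree.

\begin{corollary}
For $k\ge5$, every graph $G$ with $\delta(G)\ge\lfloor\frac{2k}3\rfloor$ and $\Delta(G)\ge Ck$ contains every tree with $k$ edges.
\end{corollary}

Section~\ref{sec:prelim} contains our conventions and three embedding lemmas. The two kinds of hosts are treated in Sections~\ref{sec:pair} and~\ref{sec:nopair}, and the proof of Theorem~\ref{thm:main} is completed in Section~\ref{sec:main}.

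\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $|H|$ for the order of a graph $H$, $N(v)$ and $N[v]$ for the open and closed neighbourhoods of $v$, and $\deg(v,W)=|N(v)\cap W|$. A \emph{partial embedding} of a forest embeds a subtree of each component. A host vertex is \emph{free} if it is not in the image, and \emph{active} if it is the image of a vertex with an unembedded neighbour. An active vertex is \emph{stuck} if it has no available free neighbour. In a rooted tree, a leaf is a vertex without children.

\subsection{A sequence of counterexamples}\label{sec:seq}
We need the following result only to dispose of small trees.

\begin{theorem}[Hyde and Reed~\cite{HR}]\label{thm:HR}
There is a function $f$ such that every graph $G$ with $\delta(G)\ge\lfloor t/2\rfloor$ and $\Delta(G)\ge f(t)$ contains every tree on $t$ vertices.
\end{theorem}

Suppose that Theorem~\ref{thm:main} is false, and put $d=\lfloor k/2\rfloor+1$. Adding a leaf if necessary, we obtain a sequence of connected graphs $G$, vertices $x\in V(G)$ and trees $T$ with
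\[
\delta(G)\ge d,\qquad \deg(x)/d\to\infty,\qquad |T|=2d,\qquad T\not\subseteq G .
\]
By Theorem~\ref{thm:HR} we have $d\to\infty$. We keep this sequence for the rest of the paper, and derive a contradiction. Note that any partial embedding of a tree with at most $d+1$ vertices can be completed greedily.

Fix a non-principal ultrafilter on the index set, and suppress the index. Every object we choose is a sequence, and a statement holds if it holds on a member of the ultrafilter. The symbols $o,O,\Omega$ refer to limits along the ultrafilter. In particular, a non-negative quantity is either $o(d)$ or $\Omega(d)$. Constants do not depend on the index.

A set is \emph{negligible} if it has size $o(d)$, \emph{bounded} if it has size $O(d)$, and \emph{huge} if it is not bounded. A \emph{hub} is a vertex with a huge neighbourhood, such as $x$. We write $A\approx B$ if $A\triangle B$ is negligible.

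We use two standard principles. First, an estimate $o(d)$, $O(d)$ or $\Omega(d)$ that holds for every choice of some object holds uniformly, since we may choose the worst object. Second, if an object exists with tolerance $\eps$ for every constant $\eps>0$, then one exists with tolerance $o(1)$, since we may let $\eps$ tend to $0$ slowly. We call this \emph{diagonalisation}.

Let $\zeta$ be the supremum of all $\alpha\in[0,1]$ for which there are a bounded set $Z$ and a huge set of vertices with at least $\alpha d$ neighbours in $Z$. Set $\theta=1-\zeta$.

\begin{lemma}\label{lem:pair}
If $0<\alpha<\zeta$, then there are disjoint sets $Z$ and $X$, with $Z$ bounded and $X$ huge, such that every vertex of $X$ has at least $\alpha d$ neighbours in $Z$, and every vertex of $Z$ has $\Omega(|X|)$ neighbours in $X$. Moreover, either all vertices of $X$ have degree at least $2d$, or none has.
\end{lemma}
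\begin{proof}
Start with such sets for some $\alpha'>\alpha$, ignoring the condition on the vertices of $Z$, and let $n=|X|$. Repeatedly delete vertices of $Z$ with fewer than $cn$ neighbours in $X$, and vertices of $X$ with fewer than $\alpha d$ neighbours in $Z$. At most $cn|Z|/((\alpha'-\alpha)d)$ vertices of $X$ are deleted, which is at most $n/2$ if the constant $c$ is small.
\end{proof}

\subsection{Tree embeddings}
Let $\Gamma_\eps(W)=W\cup\{v:\deg(v,W)\ge\eps d\}$, and let $\Gamma^j_\eps$ be the $j$th iterate of $\Gamma_\eps$. Our basic tool allows us to embed a tree while avoiding a bounded set.

\begin{lemma}\label{lem:launch}
Let $0<\eta\le\theta$ and $K$ be constants. For every bounded set $W$ there is a bounded set $W^*\supseteq W$ with the following properties.
\begin{enumerate}[(a)]
\item $G-W$ has a subgraph of minimum degree at least $\eta d/20$ that contains all vertices outside $W^*$.
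\item Consider a partial embedding of a forest $F$, $|F|\le 2d$, with no active vertex in $W^*$. It can be extended, using no new vertex of $W$, either to all of $F$, or to a partial embedding with image $U$ for which some free or active vertex $v\notin W$ has fewer than $(\zeta+\eta)d$ neighbours outside $U$, and fewer than $\eta d$ of these have degree at most $Kd$.
\item If $\zeta=0$, then $W^*\subseteq\Gamma_\eps^j(W)$ for constants $\eps,j$ that depend only on $\eta$, $K$ and the bound on $|W|/d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Set $\gamma=\eta/20$. Let $E(W)$ consist of $W$, the vertices with at least $(\zeta+\gamma)d$ neighbours in $W$, and the vertices with at least $\gamma d$ neighbours in $W$ of degree at most $Kd$. This set is bounded. Given a set $U$ with $|U|\le2d$, call $v\notin E(W)$ \emph{$W$-tight} if it has fewer than $10\gamma d$ neighbours outside $U\cup W$. Such a vertex satisfies both degree conditions in (b).

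We claim that there is a bounded set $W'\supseteq W$, independent of $U$, such that if no vertex outside $U$ is $W$-tight, then $G-U-W$ has a subgraph $H$ with $\delta(H)\ge\gamma d$ that contains all vertices outside $U\cup W'$.

To see this, repeatedly delete from $G-U-W$ a vertex of degree less than $\gamma d$, and let $D$ be the set of deleted vertices. Every vertex of $D$ has fewer than $\gamma d$ neighbours that are deleted later. Every vertex of $D\setminus E(W)$ has at least $9\gamma d$ neighbours that were deleted earlier. Hence $|D|\le2|E(W)|$, and the vertices of $D$ have degree at most $K'd$ in $G$, for a constant $K'$.

Let $E_0=E(W)$. Obtain $E_{i+1}$ from $E_i$ by adding all vertices with at least $\gamma d$ neighbours in $E_i$ of degree at most $K'd$. These sets are bounded and independent of $U$. For some $i$ below a fixed constant $I$, fewer than $\gamma d$ vertices of $D$ lie in $E_{i+1}\setminus E_i$. The first deleted vertex outside $E_{i+1}$ would then have fewer than $2\gamma d$ earlier deleted neighbours, which is impossible. So $W'=E_I$ works.

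Taking $U=\emptyset$ gives (a). For (b), let $W_0=W$, $W_{i+1}=E(W_i')$ and $W^*=W_{\lceil 3/\gamma\rceil}$. Suppose that no active vertex lies in $W_{i+1}$. Unless some free vertex is $W_i$-tight or some active vertex is $W_i'$-tight, every active vertex has at least $10\gamma d$ neighbours in the graph $H$ given by the claim for $W_i$. We can then embed $\lfloor\gamma d\rfloor$ more vertices in $H$, and afterwards no active vertex lies in $W_i$. Iterating proves (b), and (c) is clear from the construction.
\end{proof}

The second outcome in (b) is impossible if $|F|\le(\theta-\eta)d+1$. In that case we say that we \emph{launch} $F$. In particular, consider a forest of order at most $2d$ whose components have at most $(\theta-\eta)d$ vertices. We can attach it to any hub while avoiding any bounded set, by launching the components one by one, each from a neighbour of the hub outside $W^*$, where $W$ includes all vertices used so far. Here degree $Kd$ can replace the hub property, for a constant $K$ that depends on $\eta$ and on the bound for the avoided set.

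The next lemma shows that a few bad vertices cannot stop a greedy embedding.

\begin{lemma}\label{lem:absorb}
Let $B$ and $S$ be negligible sets, and let $\phi$ be a partial embedding in $G-B$ of a tree $F$ with $|F|\le d$. Suppose that $\Omega(d)$ unembedded vertices lie in subtrees hanging from vertices whose images are outside $S$. Then $\phi$ extends in $G-B$ either to $F$, or to a partial embedding that is stuck at a vertex outside $S$.
\end{lemma}
\begin{proof}
Embed all other unembedded vertices greedily, and let $R$ be the set of vertices that remain. If $R$ has $o(d)$ non-leaves, embed them outside $S$, and then add the leaves greedily.

Otherwise $R$ has at least $4\gamma d$ non-leaves, for a constant $\gamma>0$. Choose a set $R_1\subseteq R$ of $\lfloor\gamma d\rfloor$ vertices that is closed under taking descendants, and let $R_2$ be the set of their parents in $R\setminus R_1$. Embed $R\setminus R_1$ greedily. In doing so, map $R_2$ outside $S$, and map every other vertex into $S$ whenever possible. Then embed $R_1$ greedily.

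Suppose that we get stuck at $s\in S$. Then $s$ was free until we reached $R_1$, and $s$ is adjacent to all but $o(d)$ vertices of the image. At least $\gamma d$ vertices have a child in $R\setminus(R_1\cup R_2)$. All but $o(d)$ of them were mapped to neighbours of $s$, so these children were mapped into $S$. This contradicts $|S|=o(d)$.
\end{proof}

\begin{lemma}\label{lem:complete}
Let $H$ be a graph with $|H|=O(d)$ and $\delta(H)\ge|H|-o(d)$. Let $F$ be a rooted tree with $|F|\le|H|$ and $\Omega(d)$ non-leaves. Then $F$ embeds in $H$, and the image of the root can be prescribed.
\end{lemma}
\begin{proof}
There is a set $R$ of $\Omega(d)$ non-root vertices of degree at most $2$ whose closed neighbourhoods are disjoint. Indeed, either $\Omega(d)$ vertices have a leaf child, or all but $o(d)$ non-leaves have degree $2$. Embed $F-R$ greedily. Each vertex of $R$ can be mapped to all but $o(d)$ free vertices, and each free vertex can take all but $o(d)$ vertices of $R$. Hall's theorem completes the embedding.
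\end{proof}

\section{Hosts with an unbalanced bipartite subgraph}\label{sec:pair}

In this section we show that $\zeta=0$.

\subsection{Almost all neighbours on the small side}

\begin{proposition}\label{prop:one}
We have $\zeta<1$.
\end{proposition}
\begin{proof}
Suppose that $\zeta=1$. Let $A$ and $B$ be the colour classes of $T$, with $|A|=d-s$, $|B|=d+s$ and $s\ge0$. Take $Z$ and $X$ from Lemma~\ref{lem:pair} with $\alpha=1-\eps$, where the constant $\eps$ is small in terms of $T$. If $s=\Omega(d)$, we can embed $A$ in $Z$ and $B$ in $X$ greedily. So $s=o(d)$.

Suppose that some $b\in B$ is adjacent to $\Omega(d)$ leaves. Map $b$ to $y\in X$, and embed everything but these leaves between $Z$ and $X$. If $\deg(y)<2d$, keep $B$ outside $N(y)$ while doing so. As $|A|\le d$, the leaves can then be added. So there is no such $b$.

\case{Case 1:} $T$ has $\Omega(d)$ leaves.

Some class $P\in\{A,B\}$ contains $\Omega(d)$ leaves such that no vertex is adjacent to $\Omega(d)$ of them. Indeed, if $A$ has $o(d)$ leaves, then all its vertices have degree $o(d)$, since $\sum_{a\in A}(\deg_T(a)-2)=2s-1$. Let $Q$ be the other class.

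Embed $T$ minus the leaves in $P$ from the top down, with $P$ going to $Z$ and $Q$ to $X$. Choose the image of each vertex of $Q$ uniformly among the available vertices. Conditionally on the past, it is any given vertex with probability $O(1/|X|)$. Let $U$ be the image of $Q$. If the vertices of $X$ have degree at least $2d$, we can add the leaves greedily, so assume that they do not.

In the bipartite graph between $X$ and $V(G)\setminus X$, repeatedly delete a vertex of $X$ of degree less than $d-s$, or a vertex outside $X$ of degree less than $2d$. Every vertex is deleted, as otherwise $T$ embeds greedily in what is left. Write $y\prec y'$ if $y$ is deleted before $y'$. For $y\in X$, let $M(y)=N(y)\cap X$, and let $L(y)$ consist of $M(y)$ and all neighbours of $y$ that are deleted before $y$. Then $|L(y)|\ge s+1$. Also, each vertex of $L(y)$ has fewer than $2d$ neighbours $y'\in X$ with $y\prec y'$.

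Let $y$ and $y'$ be the images of two distinct vertices of $Q$. Each of the ratios
\[
\frac{|M(y)\cap U|}{|M(y)|},\qquad \frac{|M(y)\cap N(y')|}{|M(y)|},\qquad \mathbf 1_{y\prec y'}\frac{|L(y)\cap N(y')|}{|L(y)|}
\]
has expectation $O(d/|X|)=o(1)$, where we read $0/0$ as $0$. Call the pair \emph{good} if these ratios are at most $1/100$ in both orders. Fix an outcome in which all but $o(d^2)$ pairs of leaves in $P$ have distinct parents that form a good pair.

Consider a set of leaves violating Hall's condition. Each parent has $(1-\eps)d$ neighbours in $Z$, so this set contains at least half of the leaves in $P$. Hence there are four pairwise good images $y_1\prec y_2\prec y_3\prec y_4$ of its parents. Write $\{y_3,y_4\}=\{y,y'\}$ with $|M(y)|\le|M(y')|$. Then $N(y)\cup M(y')$ has at least $d$ vertices outside $U$, and $L(y_1)\cup L(y_2)$ contributes at least $1.9(s+1)$ more. So the four neighbourhoods contain at least $|P|$ vertices outside $U$, and Hall's condition is not violated after all.

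\case{Case 2:} $T$ has $o(d)$ leaves.

Now the degrees of the vertices of degree at least $3$ sum to $o(d)$, and the colour classes of every subtree differ in size by $o(d)$. Choose a subtree $T^*$ with between $10\eps d$ and $30\eps d$ vertices that is attached to the rest of $T$ at a single vertex $t^*$. Embed the rest, including $t^*$, between $Z$ and $X$, with $t^*$ going to $Z$. Continue with $T^*$, using only vertices of $X$ that have $30\eps d$ free neighbours in $Z$. This must fail. So a huge set of vertices have at least $(1-31\eps)d$ neighbours in the used part of $Z$. By diagonalisation, we may now assume that $|Z|=(1+o(1))d$ and that every vertex of the huge set $X$ has $(1-o(1))d$ neighbours in $Z$.

All but $o(d)$ vertices of $Z$ have at least $0.9|X|$ neighbours in $X$. Let $Z_0\approx Z$ be a maximal set of at most $d$ vertices with this property. Remove $Z_0$ from $X$, and set $t=d-|Z_0|=o(d)$. Any two vertices of $Z_0$ have a huge common neighbourhood in $X$.

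If $t=0$, we embed $T$ as follows. First embed greedily the vertices of $B$ of degree at least $3$ and their neighbours. Then map the rest of $A$ into $Z_0$ arbitrarily, and the rest of $B$ to common neighbours. If $t>0$, the same procedure works once some parts of $T$, bounded by vertices of $A$ in $Z_0$ and lying away from these first vertices, have been embedded so as to save $t$ vertices of $Z_0$.

Let $X^+$ be the set of vertices outside $Z_0$ with at least $d/2$ neighbours in $Z_0$. A \emph{bridge} is a path with two or three vertices in $G-Z_0$ whose ends lie in $X^+$. Extend a bridge by a vertex of $Z_0$ at each end. For a bridge with three vertices, this saves one vertex of $Z_0$ on a bare path of $T$. Two bridges with two vertices, linked through a vertex of $X$, also save one. There are $\Omega(d)$ disjoint bare paths of length $20$ in $T$. So there are neither $t$ disjoint bridges with three vertices nor $2t$ disjoint bridges.

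Let $Z_1$ be the set of vertices outside $Z_0$ with at least $|X|/200$ neighbours in $X$. They are the midpoints of disjoint bridges, so $|Z_1|<t$. Extend these bridges to a maximal family of disjoint bridges, with vertex set $B_0$. Then $|B_0|\le9t$, and by maximality $V'=V(G)\setminus(Z_0\cup B_0\cup X^+)$ induces a graph of minimum degree at least $d/3$.

Take a maximal matching between $X\setminus B_0$ and $V'$. If it has fewer than $t$ edges, add its vertices to $B_0$. Then every vertex of $X\setminus B_0$ has all its neighbours in $Z_0\cup B_0$, and thus at least $t$ in $B_0$. But the average number is at most $(1+o(1))(0.9t+11t/200)<t$. So the matching has at least $t$ edges.

Root $T$, and consider the vertices of $A$ that have at most $d/10$ descendants and whose three nearest ancestors have degree $2$. There are $\Omega(d)$ of these. Select topmost ones until their subtrees contain at least $t$ vertices of $A$. We obtain at most $t$ disjoint subtrees of total order at most $d/5$. Embed them in $V'$, mapping the edge above each of them to an edge of the matching. This saves $t$ vertices of $Z_0$.
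\end{proof}

\subsection{Some neighbours on the small side}

\begin{proposition}\label{prop:zero}
We have $\zeta=0$.
\end{proposition}
\begin{proof}
Suppose that $0<\zeta<1$. Set $\mu=\min\{\zeta,\theta\}/100$, $\eta=\mu/100$ and $\tau=\lfloor(\theta-\eta)d\rfloor$. Take $Z$ and $X$ from Lemma~\ref{lem:pair} with $\alpha=\zeta-\eta$. Let $R$ be a minimal subtree of $T$ such that all components of $T-R$ have at most $\tau$ vertices. We call these components \emph{branches}, and write $m(r)$ for the total order of the branches at $r\in V(R)$. We have $|R|>1$, as otherwise we can launch all branches from $x$. By minimality, $m(r)\ge\tau$ for every leaf $r$ of $R$.

Let $A$ and $B$ be the colour classes of $R$, in either order. We try to embed $R$ from the top down, with $A$ going to $Z$ and $B$ to $X$. The branches at a vertex of $A$ are launched from its image, avoiding $Z$. For $r\in B$, choose an image outside $W^*$, where $W$ consists of $Z$ and all used vertices. Launch from it a maximal collection of branches of total order at most $\tau$. At most $(m(r)-\tau)_+$ branches remain. Map their roots to $Z$, and launch them from there. The number of vertices of $Z$ that we use is at most
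\[
c(A)=|A|+\sum_{r\in B}(m(r)-\tau)_+ ,
\]
and the procedure succeeds if this number is at most $(\zeta-\eta)d$. Hence $c(A),c(B)>(\zeta-\eta)d$. On the other hand,
\[
c(A)+c(B)=2d-\sum_{r\in V(R)}\min\{m(r),\tau\}.
\]
It follows that $R$ is a path $r_0\dots r_L$, that the branches at its inner vertices have total order at most $5\eta d$, and that $c(A),c(B)\le(\zeta+4\eta)d$. We may assume that $m(r_L)\le m(r_0)$.

\case{Case 1:} $L\le\zeta d/2$.

If $L$ is even, the class containing both ends has cost $L/2+1$, a contradiction. So $L$ is odd. For each vertex of $Z$, at least $\zeta d/2$ other vertices of $Z$ share a huge set of neighbours in $X$ with it. We can therefore map $r_0,r_2,\dots,r_{L-1}$ into $Z$ so that consecutive ones have such a common neighbourhood. Next, embed $r_L$ and its branches greedily. This is possible because in total we use at most
\[
\tfrac{L+1}2+\tfrac{2d-(L-1)}2=d+1
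\]
vertices. Finally, choose the images of $r_1,r_3,\dots,r_{L-2}$ outside the relevant sets $W^*$, and launch all remaining branches.

\case{Case 2:} $L>\zeta d/2$.

Either $m(r_L)\le\tau+\mu d$, or all branches at $r_L$ have fewer than $\mu d$ vertices. Indeed, otherwise we let $r_L\in B$ and send the root of a large branch to $Z$, which lowers the cost by $\mu d-1$.

Let $F$ consist of the last $\lceil\mu d\rceil+1$ vertices of $R$ and their branches. Then $|F|\le(1-\zeta/5)d$. Let $K$ be such that vertices of degree greater than $Kd$ can launch branches while avoiding $Z$ and $2d$ further vertices. Map the first vertex of $F$ to a suitable $y\in X$, and launch all of $F$ but the branches at $r_L$ outside $Z^*$. Now apply Lemma~\ref{lem:launch}(b) with $W=Z$. If this embeds $F$, we continue along $R$ from $y$ by the procedure above. The cost has dropped by at least $\mu d/2-1$, so we succeed.

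Otherwise we obtain a vertex $v\notin Z$ with more than $(\theta-\eta)d$ neighbours in the image $U$, and with a neighbour $b\notin U$ of degree greater than $Kd$. By the dichotomy above, $v$ has a neighbour in the image of $r_L$ and its branches at depth at most $3\mu d+1$ below $r_L$. Also, $v$ is free or is the image of $r_L$ or of a vertex below it. So there is a path from $y$ to $b$ of length between $\mu d$ and $6\mu d$ that avoids $Z$, except possibly at $b$.

We start again, and map the final segment of $R$ onto this path, with $r_L$ going to $b$. Embed the branches at the other vertices of this segment greedily, which costs at most $5\eta d$ vertices of $Z$. Launch the branches at $r_L$ from $b$, and continue along $R$ from $y$. The total cost is at most $(\zeta+9\eta-\mu/2)d+O(1)\le(\zeta-\eta)d$, so $T$ embeds.
\end{proof}

\section{Hosts without an unbalanced bipartite subgraph}\label{sec:nopair}

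From now on $\zeta=0$, so $\Gamma_\eps(W)$ is bounded whenever $W$ is.

\subsection{Remote vertices and the shape of the tree}
A vertex or set is \emph{near} a bounded set $W$ if it lies in $\Gamma^j_\eps(W)$ for some constants $\eps>0$ and $j$. A vertex that is not near $W$ is \emph{remote} from $W$. A remote vertex has $o(d)$ neighbours in any set near $W$. By Lemma~\ref{lem:launch} and diagonalisation, any tree of order $(1-\Omega(1))d$ can be launched from a remote vertex so that all its images are remote.

A bounded set $A'$ is \emph{linked} to $A$ if a non-negligible subset of $A'$ is near $A$. This relation is symmetric. Indeed, counting edges shows that a non-negligible subset of $\Gamma^j_\eps(A)$ has a non-negligible subset of $\Gamma^{j-1}_\eps(A)$ near it, and we can iterate. In particular, if $A$ and $A'$ are not linked, then a set near $A$ and a set near $A'$ have negligible intersection.

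\begin{lemma}\label{lem:bury}
Let $0<\alpha<1$ be a constant. For every bounded set $A$ there is a set $W\supseteq A$ near $A$ with the following property. Let $|U|\le2d$, and let $H$ be the largest subgraph of $G-U$ of minimum degree at least $\alpha d/10$. Then $|G|-|H|\le K_\alpha d$, for a constant $K_\alpha$ that depends only on $\alpha$. If moreover $|U\cap W|\le(1-\alpha)d$, then $H$ contains all but at most $\alpha d/10$ vertices of $A\setminus U$.
\end{lemma}
\begin{proof}
Let $\beta=\alpha/10$. We obtain $H$ from $G-U$ by repeatedly deleting vertices of degree less than $\beta d$. Let $D$ be the set of deleted vertices. As in Lemma~\ref{lem:launch}, we have $|D|\le2|\Gamma_\beta(U)|$, which gives $K_\alpha$.

Let $\gamma=\beta^2/K_\alpha$, $W_i=\Gamma^i_\gamma(A)$ and $W=W_I$, where $I=\lceil K_\alpha/\gamma\rceil+1$. For some $i<I$, at most $\gamma d$ vertices of $U\cup D$ lie in $W_{i+1}\setminus W_i$. At most $\beta d$ vertices of $W_i$ have $\beta d$ or more neighbours in $(U\cup D)\setminus W_{i+1}$. No other vertex of $W_i$ is deleted, since the first one would have degree less than $(3\beta+\gamma+1-\alpha)d<d$.
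\end{proof}

Let $z$ be a vertex such that all components of $T-z$ have at most $d$ vertices. Two of these components, $F_1$ and $F_2$, have $(1-o(1))d$ vertices. Otherwise we could map $z$ to $x$, embed the largest component greedily, and launch the others.

Root $T$ at $z$, and let $0<\eta\le10^{-3}$ be a constant. Let $u_i$ be the lowest vertex of $F_i$ whose subtree $\Lambda_i$ has more than $(1-\eta)d$ vertices. We call $\Lambda_1$ and $\Lambda_2$ the \emph{ends}. The \emph{spine} is the path $u_1=s_0,\dots,s_L=u_2$. Write $z=s_\ell$, $h_1=\ell$ and $h_2=L-\ell$. The subtrees hanging from inner vertices of the spine are \emph{twigs}. The inner vertices and the twigs have at most $2\eta d$ vertices in total.

By launching from $x$, we see that each of the following would give a copy of $T$:
\begin{enumerate}[(A)]
\item an embedding of $F_1$, $F_2$ and $z$ with $z\mapsto x$;
\item an embedding of $T-(\Lambda_i-u_i)$ with $u_i\mapsto x$, for $i=1$ or $i=2$.
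\end{enumerate}
In particular, if $h_i=1$ then $|F_i|\le d-1$, as otherwise (B) can be found greedily.

\subsection{Long spines}

\begin{proposition}\label{prop:long}
For some $\eta$ we have $L=O(1)$.
\end{proposition}
\begin{proof}
Suppose that $L\to\infty$ for every $\eta$.

\begin{claim}
Some bounded set spans $\Omega(d^2)$ edges.
\end{claim}
Suppose not. Then for every bounded $W$, all but $o(d)$ vertices have $o(d)$ neighbours in $W$.

Assume first that no vertex of $F_2$ has $(1-o(1))d$ leaf children. Then $F_2$ has a subtree $F_0$ of order $\Omega(d)$ that contains its root, and such that $\Omega(d)$ vertices lie at distance at least $2$ from $F_0$. This is clear if there are $\Omega(d)$ non-leaves. Otherwise, list the non-leaves from the top down, and take the shortest initial segment with $\eps d$ leaf children, together with these leaves.

Embed $F_1$ and $z$ greedily with $z\mapsto x$. Then embed $F_0$, its neighbours and the rest of $F_2$, in this order. Use only vertices with $o(d)$ neighbours in the image of $F_1$ and, once $F_0$ is embedded, $o(d)$ neighbours in the image of $F_0$. There is always room, so we obtain (A).

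So we may assume that $u_1$ and $u_2$ both have $(1-o(1))d$ leaf children, and that $u_2$ has at most as many as $u_1$. Delete these leaves, and let $t=o(d)$ be the number of edges that remain. Then $u_2$ had at most $d-\lfloor t/2\rfloor-1$ leaf children. Call a vertex of $G$ \emph{safe} if it has degree at least $2d$. It suffices to embed the remaining tree so that $u_1$ goes to a safe vertex, and the image $q$ of $u_2$ is safe or has at most $\lfloor t/2\rfloor+1$ used neighbours. Each remaining subtree below $u_2$ has at least two vertices, and can be added last with only its root in $N(q)$. So we may assume that there are no such subtrees.

Take a longest path $v_0\dots v_j$ with $0\le j\le L$ and with safe ends. We may assume that $j<L$. Map $s_0,\dots,s_j$ onto it. Then embed $s_{j+1},\dots,s_{L-1}$, the vertices off the spine, and finally $u_2$. Choose each image uniformly among the free vertices in a fixed set of $d$ neighbours of the preceding vertex. By the maximality of $j$, the new images of spine vertices are not safe, and $q$ is not adjacent to two consecutive vertices of $v_0\dots v_j$.

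Each of the other used vertices, apart from the image of $s_{L-1}$, is adjacent to $q$ with probability $o(1)$. For a vertex off the spine, this holds because two sets of size $d$ are joined by $o(d^2)$ edges. For the image $v$ of a spine vertex, it holds because with high probability the image of $s_{L-1}$ has $o(d)$ neighbours in the bounded set $N(v)$. So in some outcome $q$ is adjacent to at most half of these vertices, and hence to at most $\lfloor t/2\rfloor+1$ used vertices. This proves the claim.

\medskip
Mader~\cite{Mader} proved that average degree $4r$ forces an $r$-connected subgraph. So $G$ has a bounded $\kappa d$-connected subgraph $K$, for a constant $\kappa>0$. Fix a constant integer $J_0\ge6|K|/(\kappa d)$. After the deletion of at most $\kappa d/2$ vertices, $K$ has diameter at most $J_0$. Now fix $\eta\le\kappa/(100(J_0+1))$. Let $P=v_0\dots v_D$ be a shortest path from $x$ to $K$. Every vertex has at most three neighbours on $P$.

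\begin{claim}\label{cl:cut}
If $L-D\to\infty$, then no vertex of $P$ is a cut vertex of $G$.
\end{claim}
If $x$ is a cut vertex, we obtain (A) by embedding $F_1$ and $F_2$ in different components of $G-x$. So let $c=v_r$ be a cut vertex with $r\ge1$. Let $O$ be the component of $G-c$ that contains $x$, and let $O'$ be the union of the other components. Both have minimum degree at least $d-1$, and $O$ is huge. We may assume that $h_2\to\infty$. Moving $z$ one step along the spine if necessary, we may also assume that $|F_2|\le d-1$.

If $c$ has at least $d/2$ neighbours in $O$, map $z$ to $v=c$, and embed $F_1$ in $O'$. If not, and $\ell\ge2$, embed $F_1$ in $O'+c$ with $s_{\ell-1}\mapsto c$, and map $z$ to a neighbour $v\in O$ of $c$. In both cases, let $A$ be a set of $\lfloor d/2\rfloor$ neighbours of $v$ in $O$. Take $W$ from Lemma~\ref{lem:bury} with $\alpha=1/2$, and add $c$ to it.

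A shortest path in $O+v$ from $v$ to a vertex outside $W^*$ has length $O(1)$. Continue the spine along this path, and launch $(1-4\eta)d$ vertices of $F_2$ from its end, avoiding $W$. Complete $F_2$ greedily in $O-v$. By Lemma~\ref{lem:bury}, the twigs at $z$ can now be embedded in $O$, with their roots in $A$. So $T$ embeds.

It remains to consider the case that $\ell=1$ and $c$ has at least $d/2$ neighbours in $O'$. If $r\ge2$, map $s_0,\dots,s_r$ along $P$, embed the subtree of $s_r$ in $O'+c$, and embed the other twigs in $O$. This gives (B). If $r=1$, map $z$ to $x$, embed $F_2$ in $O'+c$, and embed $F_1$ in $O-x$, using $|F_1|\le d-1$. This gives (A), and proves the claim.

\medskip
We say that $K$ is \emph{far} if $L-D\le O(1)$. In that case set $J=(L-D)_+$, and otherwise set $J=J_0$. For $0<i<L$, let $w_i$ count $s_i$ and the vertices of its twigs. Let $K_1=\lceil12K_{1/2}\rceil$. Let $a_1$ be the sum of the $w_i$ with $J<i<\ell$, omitting the $K_1$ largest terms. Define $a_2$ in the same way for $\ell<i<L-J$.

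If one of $h_1,h_2$ is $O(1)$, let it be $h_1$, and call every $i$ with $0<i\le\ell$ \emph{heavy}. Otherwise, name the sides so that $a_2\ge a_1$, and call such an $i$ heavy if $w_i>a_2/(2K_1)$. In both cases $h_2\to\infty$, $a_2\to\infty$, and there are $O(1)$ heavy indices.

Given a path $P'$ starting at $x$, take $d$ neighbours of its vertex at position $i$, for each heavy $i$ that is at most its length. Let $W$ be the set given by Lemma~\ref{lem:bury} for these neighbours and $\alpha=1/2$. Add $K$ to $W$ if $K$ is not far. There is a constant $N$ such that $|W^*|<Nd$ for all $P'$.

If $K$ is far, let $P'=v_0\dots v_{L-J}$ and $e=v_{L-J}$. Since $W^*$ lies within distance $O(1)$ of the first $\ell+1$ vertices of $P$, we have $e\notin W^*$.

If $K$ is not far, we first find a path $P'$ from $x$ to $K$ such that the component of $G-P'$ containing $K-P'$ has more than $Nd$ vertices. Let $C_j$ be the component of $G-\{v_0,\dots,v_j\}$ that contains $K-v_D$. If $C_D$ is huge, take $P'=P$. Otherwise, let $j\ge\max\{0,D-5N\}$ be least such that $C_j$ is bounded. Claim~\ref{cl:cut} implies that $j\ge1$. By the same claim and Menger's theorem, there are two disjoint paths from $K$ to $\{v_0,\dots,v_j\}$. Since $v_D\dots v_j$ is one such path, we may require one of them to end at $v_j$. Choose them with minimum total length, which is $O(1)$ as $C_j$ is bounded.

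Let the other path end at $v_i$, and let $P'$ be its union with $v_0\dots v_i$. Then $v_j$ lies in the component of $K-P'$. This component is large enough, because either $v_j$ has distance $5N$ from $K$, or the huge set $C_{j-1}\setminus C_j$ belongs to it. Now take a shortest path $P''$ in $G-P'$ from $K$ to a vertex $e\notin W^*$. It has length $O(1)$.

Fix $m$ with $L-J\le m\le L$, taking $m=L-J$ if $K$ is far. Map an initial segment of the spine onto $P'$. If $K$ is not far, also map the segment ending at $s_m$ onto $P''$. So $s_m\mapsto e$ in both cases. Call these images \emph{rigid}. Every vertex of $G$ has $O(1)$ rigid neighbours. By the minimality of the paths, all but at most $3\eta d$ vertices have at most nine.

Let $F$ be the subtree of $s_m$, so that $|F|\le d-a_2$. Launch $(1-4\eta)d$ of its vertices from $e$, avoiding $W$, and complete $F$ greedily. Apply Lemma~\ref{lem:bury} to the used set $U$ to obtain $H$. Call a rigid vertex \emph{buried} if it has fewer than $d/20$ neighbours in $H$. Counting edges to $G-H$ shows that at most $K_1$ vertices are buried, and no vertex with a heavy index is buried. Hence $F$ and the twigs at buried vertices have at most $d-a_2+a_2/2$ vertices in total. So we can embed these twigs greedily. Then we embed the twigs at the other rigid vertices in $H$.

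If $K$ is far, this gives (B). Otherwise we have $J+1$ partial embeddings, one for each $m$, and each uses at most $7\eta d$ vertices of $K$. Avoiding all of them, walk in $K$ from the end of $P'$ for a suitable number of steps, and then reach the start of $P''$ in at most $J$ further steps. This completes the spine for one value of $m$. Embedding the remaining twigs in $K$, we obtain (B).
\end{proof}

As $\eta$ decreases, the spine can only shrink. So we may fix $\eta$ such that the spine is the same for all smaller constants. Then $L=O(1)$, the twigs have $o(d)$ vertices in total, and $|\Lambda_i|=(1-o(1))d$.

\subsection{Almost complete subgraphs}
An end is \emph{thick} if it has $\Omega(d)$ non-leaves. Any other end is \emph{starlike} if its root has $\Omega(d)$ leaf children, and \emph{leafy} if not. A starlike end is a \emph{near-star} if its root has $(1-o(1))d$ leaf children.

A \emph{home} is a pair $(X,Y)$ of sets of size $(1+o(1))d$, not necessarily disjoint, such that every vertex of either set has $(1-o(1))d$ neighbours in the other. A \emph{near-clique} is a set $Q$ of size $(1+o(1))d$ with $N(v)\approx Q$ for all $v\in Q$. Any vertex $v$ with $N(v)\approx Q$ is a \emph{member} of $Q$. Note that $(Q,Q)$ is a home, that only $o(d)$ vertices outside $Q$ have $\Omega(d)$ neighbours in $Q$, and that two near-cliques are disjoint or satisfy $Q\approx Q'$.

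\begin{lemma}\label{lem:home}
Let $\Lambda$ be an end, let $U$ be bounded, and let $p$ be remote from $U$. Suppose that $\Lambda$ has no embedding in $G-U$ with its root at $p$.
\begin{enumerate}[(i)]
\item If $\Lambda$ is thick, then $p$ is a member of a near-clique.
\item If $\Lambda$ is neither thick nor a near-star, then there is a home $(X,Y)$ such that $p$ has $(1-o(1))d$ neighbours in one of its sides. If $\Lambda$ is leafy and its levels are assigned alternately to this side and the other, starting with the children of the root, then all but $o(d)$ leaves have their parent assigned to $X$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every subtree hanging from the root has at most $(1-\eta)d$ vertices. So these subtrees can be split into two forests $R_1$ and $R_2$, each of order $\Omega(d)$.

\case{Proof of (i).} Let $R_2$ contain $\Omega(d)$ non-leaves, and take small constants $\eps\ll\alpha\ll\beta$. By Lemma~\ref{lem:launch}(c), with $\eps$ in place of $\eta$, there is a set $U'$ near $U$ such that $(U\cup S)^*\subseteq U'\cup S$ for all negligible $S$. By Lemma~\ref{lem:launch}(a), $G-\Gamma_\eps(U')$ has a subgraph $H$ with $\delta(H)\ge d/20$ whose complement is near $U$. We first show the following.
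\begin{itemize}
\item[$(\ast)$] Suppose that a partial embedding of $\Lambda$ in $H$, rooted at $p$, leaves $\alpha d$ non-leaves unembedded. Then $\Omega(d)$ vertices of degree at most $(1+2\eps)d$ are adjacent to all but $2\eps d$ vertices of its image.
\end{itemize}
Otherwise the set $S$ of these vertices is negligible. There is room to embed all children of embedded vertices outside $U'\cup S$. A vertex outside $S$ has at least $\eps d$ neighbours outside the image of any extension. So Lemma~\ref{lem:launch}(b), with $W=U\cup S$, embeds $\Lambda$. This proves $(\ast)$.

List the non-leaves of $R_2$ from the top down, and launch the first $\alpha d$ of them to a set $U_0$ of vertices remote from $U$. Let $C$ be the bounded set of vertices of degree at most $2d$ with at least $\alpha d/2$ neighbours in $U_0$. By $(\ast)$, there is a set $W$ near $U_0$ that contains all but $4\eps d$ vertices of the image of every extension to which $(\ast)$ applies. As $U_0$ is not linked to $U$, only $o(d)$ vertices have $\eps d$ neighbours both in $W$ and outside $H$. Delete these from $H$.

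Now embed the next $\alpha d$ non-leaves, and one child of each. At every step, choose the image uniformly among the free neighbours in $H$ of the image of the parent. For $v\in C$, let $X_v=\{y:|N(y)\setminus N(v)|\le\alpha d\}$. By Azuma's inequality and a union bound, there is an outcome with the following property. For each of the $O(d)$ sets $W\cap N(v)$ and $X_v$, the number of steps landing in it is within $o(d)$ of the sum of the conditional probabilities, and the same holds for the steps that place the $\alpha d$ non-leaves.

Let $v$ be a vertex given by $(\ast)$ for this outcome, or for an extension of it. In all but $\sqrt\eps d$ steps, the probability of missing $W\cap N(v)$ was at most $7\sqrt\eps$. At such a step the image of the parent has fewer than $\eps d$ neighbours outside $H$. So it lies in $X_v$, and there are at least $(1-4\alpha)d$ candidates. Thus all but $\sqrt\eps d$ of the $\alpha d$ non-leaves were mapped into $X_v$. Consequently, at one of these steps the probability of missing $X_v$ was at most $\alpha$. Hence $|N(v)\cap X_v|\ge(1-6\alpha)d$. Moreover, any two such vertices $v,v'$ satisfy $|N(v)\triangle N(v')|\le10\alpha d$, as both are adjacent to almost all candidates of a common step.

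Let $Q=N(v)$. Only $O(\alpha)d$ vertices outside $Q$ have $d/100$ neighbours in $Q\cap X_v$. Deleting these and $Q$ from $H$ leaves a graph of minimum degree at least $d/30$. If $p$ had $\beta d$ neighbours outside $Q$, we could embed $\beta d/4$ vertices of $R_1$ in this graph, and $(\ast)$ would give a vertex $v'$ with $|N(v')\setminus Q|>10\alpha d$. So $p$ has fewer than $\beta d$ neighbours outside $Q$. Diagonalising, and deleting $o(d)$ vertices from $Q$, we obtain (i).

\case{Proof of (ii).} If $\Lambda$ is starlike, let $R_1$ consist of the leaf children of the root. Embed the non-leaves of $\Lambda$ in any way, using only vertices remote from $U$. Each image has $(1-o(1))d$ free neighbours outside $U$. As the leaves cannot be added, some set of leaves violates Hall's condition. This set contains all but $o(d)$ leaves, and the images $y$ of their parents all satisfy $N(y)\approx Y$ for one set $Y$ of size $d$. We can re-embed either forest while keeping the other, so $Y$ does not depend on the embedding, up to $\approx$. If we only require the images to lie outside $\Gamma_\eps(U)$, the same holds with errors $O(\eps)d$.

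Let $\eps\ll\beta$ be constants, let $X=\{y:|N(y)\triangle Y|<\beta d\}$, and let $W=X\cup\Gamma_\eps(U)$. These sets are bounded. Suppose that one of the forests has $\Omega(d)$ leaves whose parents are not the root and have depth of a given parity. Suppose also that there is a non-negligible bounded set $N'\subseteq N(p)$ such that, for odd parity, $N'\cap X=\emptyset$, or, for even parity, each vertex of $N'$ has $\beta d$ neighbours outside $X$.

If half of the vertices of $N'$ have $\beta d/2$ neighbours outside $W^*$, map the top non-leaves of the forest to these vertices, and launch the lower ones outside $W$. Otherwise there is a bipartite subgraph of minimum degree $\Omega(d)$ with one side in $N'$ and the other in $W^*$, or in $W^*\setminus X$ for even parity. We embed the non-leaves of the forest in it. As $p$ is remote from $U$, we can avoid $\Gamma_\eps(U)$ in both cases. So $\Omega(d)$ leaves have their parents outside $X$, a contradiction.

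By diagonalisation, we may now take $X$ to consist of vertices $y$ with $N(y)\approx Y$. For odd parity, all but $o(d)$ neighbours of $p$ lie in $X$, and we shrink $X$ to these neighbours. For even parity, all but $o(d)$ neighbours of $p$ have all but $o(d)$ of their neighbours in $X$. Then $|X|\ge(1-o(1))d$. Also $N(p)\approx Y$, since only $o(d^2)$ edges go from $X$ to vertices outside $Y$. If both parities occur, we may take $X\approx Y$. Trimming $X$ and $Y$ gives the required home.
\end{proof}

\begin{lemma}\label{lem:closed}
Suppose that one of the ends is thick. Let $x=v_0,\dots,v_h$, with $h<L$, be a path whose last vertex is a member of a near-clique. Then some $v_j$ with $j\ge1$ is a member of a near-clique $Q$ for which there is a set $B\not\ni x$ of $d$ vertices, each of which is a member of $Q$ or one of $v_1,\dots,v_{j-1}$.
\end{lemma}
\begin{proof}
Let $\Lambda_2$ be thick. Every path of length $L$ from $x$ ends at a member of a near-clique. Indeed, we can map the spine onto the path and add the twigs greedily. Since (B) fails, Lemma~\ref{lem:home}(i) then applies with $U$ negligible.

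Let $v_j$ be the first vertex of the given path that is a member of a near-clique $Q$. Replace the later vertices by vertices of $Q$ to obtain a path $P=v_0\dots v_{L-1}$. It suffices to show that every neighbour $w\notin P$ of $v_{L-1}$ is a member of $Q$, as we can then choose $B\subseteq N[v_{L-1}]\setminus\{x\}$. So suppose that $w$ is a member of a near-clique $Q'$ disjoint from $Q$. No vertex of $P$ is a member of $Q'$.

Let $S$ be the set of vertices with at least $d/2$ neighbours in $Q'$ and at least two on $P$. If $S$ is not negligible, then some $v_a$ and $v_b$ with $a<b$ have $\Omega(d)$ common neighbours in $Q'$. We can then extend $v_0\dots v_a$ through $Q'$ to a path of length $L$ that ends at $v_b$. But $v_b$ is not a member of any near-clique. So $S$ is negligible.

Map the spine onto $P$ followed by $w$. Embed $(1-\eps)d$ vertices of $\Lambda_2$, including all children of the root, in $Q'\setminus S$, where the constant $\eps$ is small. A stuck vertex would have at least $d/2$ neighbours in $Q'$ and at least two on $P$. So Lemma~\ref{lem:absorb} completes $\Lambda_2$ in $G-P$. Each vertex of $P$ has $\Omega(d)$ neighbours outside $Q'$, and almost all vertices outside $Q'$ have $o(d)$ neighbours in $Q'$. Hence the twigs can be embedded outside $Q'$, and we obtain (B).
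\end{proof}

\begin{lemma}\label{lem:gates}
Let $(X,Y)$ be a home, and let $a\ne b$ be vertices. Neither of the following can hold.
\begin{enumerate}[(i)]
\item The vertices $a$ and $b$ are hubs with $\Omega(d)$ common neighbours in $X$.
\item There are homes $(X_a,Y_a)$ and $(X_b,Y_b)$ such that the three homes have pairwise negligible intersections, $a$ has $(1-\eta/5)d$ neighbours in each of $X$ and $X_a$, and $b$ has $(1-\eta/5)d$ neighbours in each of $X$ and $X_b$.
\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $|F_2|\le d-1$. Let $m\in\{\ell,\ell+1\}$ be even, and let $F=F_2+s_m$, so that $|F|\le d$. Embed $F$ in $G-a$ with $s_m\mapsto b$, as follows. In case (i), launch all but $\eps d$ vertices outside $X\cup Y$, for a small constant $\eps$. In case (ii), embed all but $\eta d/4$ vertices in $(X_b,Y_b)$. Then complete $F$ greedily.

Map $u_1$ to $a$. Embed $s_1,\dots,s_{m-1}$ and the remaining twigs in $(X,Y)$, with $s_1$ and $s_{m-1}$ going to common neighbours of $a$ and $b$. In case (i), launch $\Lambda_1$ from $a$. In case (ii), split $\Lambda_1-u_1$ into two forests of order at most $(1-\eta)d$, and embed one in $(X,Y)$ and the other in $(X_a,Y_a)$. In both cases $T$ embeds.
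\end{proof}

\subsection{Short spines}

\begin{proposition}\label{prop:short}
There is an embedding of $T$ in $G$.
\end{proposition}
\begin{proof}
Suppose not. Our aim is to find (A). For $i=1,2$, embed $F_{3-i}$ and $z$ greedily with $z\mapsto x$, and let $U_i$ be the image. By launching and diagonalisation, there is a family $\mathcal P_i$ of paths of length $h_i$ from $x$ such that $|\mathcal P_i|/d\to\infty$, the paths are disjoint apart from $x$, and their other vertices are remote from $U_i$.

Let $P\in\mathcal P_i$ end at $p$. Map the part of the spine from $z$ to $u_i$ onto $P$, and launch the twigs of $F_i$ avoiding $U_i$. Since (A) fails, Lemma~\ref{lem:home} applies at $p$. We associate the following objects with $P$.
\begin{itemize}
\item If $\Lambda_i$ is thick, Lemma~\ref{lem:closed} gives a home $(Q,Q)$ and a set $B(P)$.
\item If $\Lambda_i$ is starlike, let $B(P)$ consist of $p$ and $d-1$ of its neighbours other than $x$. Unless $\Lambda_i$ is a near-star, Lemma~\ref{lem:home} also gives a home.
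\item If $\Lambda_i$ is leafy, Lemma~\ref{lem:home} gives a home $(X(P),Y(P))$.
\end{itemize}
The \emph{territory} $A(P)$ is the bounded set formed by $P-x$, by $d$ neighbours of each vertex of $P-x$, and by these objects.

Two paths are \emph{separated} if all vertices of each, other than $x$, are remote from the territory of the other. Their territories are then not linked, since otherwise a vertex of one path would be near the territory of the other. A bounded set meets only an $o(1)$ proportion of the paths outside $x$. So two independent uniformly random paths, from the same family or from different ones, are separated with probability $1-o(1)$. From now on, $P_i\in\mathcal P_i$ are random and separated, and $p_i$ is the last vertex of $P_i$.

\begin{claim}\label{cl:reserve}
Let $\Lambda_1$ be thick or starlike. Let $U$ be contained in $A(P_2)$ up to $o(d)$ vertices, and be disjoint from $B(P_1)$ and $P_1-x$. Then $F_1$ embeds in $G-U-x$, with its root in $N(x)$ and with all but $o(d)$ vertices in $A(P_1)$.
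\end{claim}
If $\Lambda_1$ is thick, follow $P_1$ up to the vertex $v_j$ from Lemma~\ref{lem:closed}, and launch the twigs above $v_j$. As $|B(P_1)|=d\ge|F_1|$, Lemma~\ref{lem:complete} embeds the rest in the free part of $B(P_1)$.

If $\Lambda_1$ is starlike, follow $P_1$ and launch the twigs. Embed the vertices of $\Lambda_1$ other than the leaf children of $u_1$ in the home, or launch them if $\Lambda_1$ is a near-star. Then add the leaf children in $B(P_1)$. This proves the claim.

\begin{claim}\label{cl:cross}
Let $\Lambda_2$ be thick or leafy. Then no neighbour $w\notin P_1$ of $p_1$ has $\Omega(d)$ neighbours in the home of $P_2$. If $h_2\ge2$, then no such $w$ has any neighbour in this home.
\end{claim}
Otherwise, map $s_0,\dots,s_\ell$ onto $P_1$ and $s_{\ell+1}$ to $w$, and continue $F_2$ into the home. Let $\beta$ be a small constant. Let $S$ be the set of vertices with $\beta d/2$ neighbours in the home and a neighbour on $P_1-x$. It is negligible, as the paths are separated. Since $\Lambda_2$ is not a near-star, we can embed at least $\beta d$ vertices of $F_2$ in the home so that $\Omega(d)$ unembedded vertices hang from images outside $S$.

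A stuck vertex would be adjacent to almost all of the image and to at least two vertices of $P_1$, so it would lie in $S$. Hence Lemma~\ref{lem:absorb} completes $F_2$ in $G-P_1$. The home is not linked to $A(P_1)$, so Lemma~\ref{lem:bury}, with $\alpha=\beta/2$, gives room for the twigs at $s_1,\dots,s_\ell$. We obtain (B), which proves the claim.

\case{Case 1:} Neither end is leafy.

By Claim~\ref{cl:reserve}, applied to each side in turn, it suffices to find $P_1$ and $P_2$ with $B(P_1)\cap B(P_2)=\emptyset$. For two thick ends this is automatic, as no vertex is a member of two disjoint near-cliques. For one thick and one starlike end it follows from Claim~\ref{cl:cross}. So let both ends be starlike, and suppose that $w\ne x$ is a common neighbour of $p_1$ and $p_2$.

Assume first that $h_2\ge2$. Before choosing $P_1$, fix two paths of length $h_2-2$ in $G-x$ that start at $p_2$ and are otherwise disjoint, and fix $d$ neighbours of the last vertex of each. With high probability, the vertices of $P_1-x$ are remote from all these vertices. Map the spine onto $P_1$, followed by $w$ and one of the two paths that avoids $w$. Launch the twigs at $s_1,\dots,s_\ell$, avoiding the fixed neighbours. Then complete $F_2$ greedily, adding the leaf children of $u_2$ last. At most one of the fixed neighbours, namely $x$, is used outside $F_2$. So this succeeds and gives (B). The case $h_1\ge2$ is symmetric.

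Now let $h_1=h_2=1$, so that $|F_2|\le d-1$. Take $W_i$ from Lemma~\ref{lem:bury} for the $d$ chosen neighbours of $p_i$ and a small $\alpha$. Then $W_1\cap W_2$ is negligible, so $w$ has $d/3$ neighbours outside $W_i$ for some $i$. Map the spine to $x,p_i,w$, and embed $F_2$ greedily, with $2\alpha d$ leaf children of $u_2$ outside $W_i$. Lemma~\ref{lem:bury} gives room for the twigs at $z$, and we obtain (B).

\case{Case 2:} Some end is leafy.

Let $\eps=\eta/10$, and let $\eps_1\ll\eps$ be a constant. We make the following definitions for each leafy side $i$. A vertex $w$ is \emph{popular} if the average of $\deg(w,X(P))$ over $P\in\mathcal P_i$ is at least $\eps_1d$. Such a vertex has $\Omega(d)$ neighbours in each of arbitrarily many almost disjoint homes, so it is a hub.

Let $\Sigma(P)$ consist of $x$ and the popular vertices with at least $\eps_1d$ neighbours in $X(P)$. By Lemma~\ref{lem:gates}(i), any two of these have $o(d)$ common neighbours in $X(P)$. So $|\Sigma(P)|=O(1)$, and after deleting $o(d)$ vertices from $X(P)$, we have $|N[y]\cap\Sigma(P)|\le1$ for all $y\in X(P)$. Choose $N_y\subseteq N[y]\setminus\Sigma(P)$ with $|N_y|=d$ and $N_y\approx Y(P)$. For uniformly random $P\in\mathcal P_i$ and $y\in X(P)$,
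\begin{equation}\label{eq:spread}
\Pr(w\in N_y)\le2\eps_1\quad\text{for every vertex }w .
\end{equation}

Call $w$ \emph{strong} for $P$ if $w\in N_y$ for at least a $1-\eps$ proportion of the vertices $y\in X(P)$. Let $D_y$ be the set of vertices of $N_y$ that are not strong. Let $y,y'\in X(P)$ be independent and uniform, and set $\delta=|N_y\setminus N_{y'}|=|N_{y'}\setminus N_y|$. Given $y$, the expectation of $|D_y\setminus N_{y'}|$ is at least $\eps|D_y|$. So with probability at least $\eps/2$ we have $\delta\ge\eps|D_y|/2$. As $|D_{y'}|\le|D_y|+\delta$, it then follows that
\begin{equation}\label{eq:gain}
|N_y\cup N_{y'}|=d+\delta\qquad\text{and}\qquad\delta\ge\tfrac\eps5\big(|D_y|+|D_{y'}|\big).
\end{equation}

If both ends are leafy, then with probability at least $9/10$ no vertex is strong for both $P_1$ and $P_2$. Indeed, strong vertices are not popular, so each of them is strong for at most a $2\eps_1$ proportion of $\mathcal P_2$. If the statement failed, we would find $P_1$ and two paths in $\mathcal P_2$, pairwise separated, with distinct vertices $a$ and $b$ as in Lemma~\ref{lem:gates}(ii). If only one end is leafy, then no strong vertex of its path lies on the other path or in its set $B$. This follows from separation and Claim~\ref{cl:cross}.

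For a leafy side $i$, let the \emph{core} of $F_i$ consist of all vertices except the leaves of $\Lambda_i$ whose parent is assigned to $X(P_i)$. It has $o(d)$ vertices. We embed it avoiding the other path, its strong vertices or its set $B$, and the other core. The spine goes onto $P_i$. The twigs go into a subgraph given by Lemma~\ref{lem:launch}(a), and the core of $\Lambda_i$ goes into the home. Each vertex off the spine is placed uniformly among the $\Omega(d)$ available vertices, so it takes any given value with conditional probability $O(1/d)$.

On each leafy side, pick two independent uniformly random leaves outside the core, and let $y_i$ and $y_i'$ be the images of their parents. With probability $\Omega(1)$, the two parents are distinct on each side. Given this event and the paths, the images are independent and uniform in the sets $X(P_i)$, up to total variation distance $o(1)$.

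For a leafy side, let $C_i$ be the union of $N_{y_i}$, $N_{y_i'}$ and the image of the core. For any other side, let $C_i=B(P_i)\cup(P_i-x)$. We claim that for a leafy side $i$ and $y\in\{y_i,y_i'\}$,
\begin{equation}\label{eq:loss}
\mathbb E\,\frac{|D_y\cap C_{3-i}|}{|D_y|}\le5\eps_1 .
\end{equation}
A given vertex lies on the other path or in the other core with probability $o(1)$. So if the other end is leafy, \eqref{eq:loss} follows from~\eqref{eq:spread}. If it is thick, a given vertex lies in $B(P_{3-i})$ with probability $o(1)$, because it cannot be a member of two disjoint near-cliques. If it is starlike and $h_i=1$, the same holds: otherwise some hub ends a path of length $L$ from $x$, and we can launch both ends. If it is starlike and $h_i\ge2$, then by Claim~\ref{cl:cross} the set $N_y$ meets $B(P_{3-i})$ only on $P_{3-i}$.

Call the chosen leaves \emph{good} if on each leafy side~\eqref{eq:gain} holds for $y_i,y_i'$, and $|D_y\cap C_{3-i}|\le\frac\eps5|D_y|$ for $y\in\{y_i,y_i'\}$. As $\eps_1\ll\eps$, Markov's inequality shows that with probability $\Omega(1)$ the leaves are good and no vertex is strong for both paths. So we can fix the paths and the embeddings of the cores such that no vertex is strong for both paths, and a proportion $\Omega(1)$ of the choices of leaves is good. For a good choice, set $A_i=N_{y_i}\cup N_{y_i'}$. By~\eqref{eq:gain}, the loss from $D_{y_i}\cup D_{y'_i}$ is at most the gain $\delta$. Hence:
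\begin{itemize}
\item $A_i$ has at least $d$ vertices outside the other core, or outside $C_{3-i}$ if the other end is not leafy;
\item if both ends are leafy, then $|A_1\cup A_2|\ge2d$.
\end{itemize}

We now check Hall's condition for the remaining leaves of the leafy sides. Let $I$ be a set of such leaves, and say that $I$ is \emph{full} on a side if it misses at most $\gamma d$ of them there, where the constant $\gamma$ is small. There is a good choice whose leaves lie in $I$ on all full sides. As $|F_i|\le d$, the bounds above give enough free neighbours for the full sides. On a side that is not full, any one parent has $(1-o(1))d$ free neighbours in its own home, and these suffice. So the leaves can be embedded.

If both ends are leafy, we have found (A). Otherwise, let $\Lambda_2$ be the leafy end. We have embedded $F_2$ outside $C_1$. By augmenting a matching that puts all but $o(d)$ leaves into $Y(P_2)$, we may assume that all but $o(d)$ vertices of the image lie in $A(P_2)$. Claim~\ref{cl:reserve} now embeds $F_1$, and we have found (A).
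\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:main}
If the theorem is false, we obtain the sequence of counterexamples from Section~\ref{sec:seq}. By Propositions~\ref{prop:one} and~\ref{prop:zero}, it has $\zeta=0$. By Proposition~\ref{prop:long}, the spine of $T$ has length $O(1)$ for a suitable $\eta$. Proposition~\ref{prop:short} then embeds $T$ in $G$, a contradiction.\qed

\end{document}
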